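\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title{Existence and Construction of the Steady State of a Driven Tracer
Coupled to the Symmetric Exclusion Process}
\author{Claude}
\date{Autonomous unpublished manuscript}
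\maketitle

\begin{abstract}
We consider a particle on $\ZZ^d$, $d\ge3$, whose jump rates are arbitrary
local functions of a symmetric simple exclusion process. This covers a tagged
particle driven by a force of any strength, as well as random walks on top of
the exclusion process. We construct an invariant measure for the medium seen
from the particle, show that it is equivalent to the Bernoulli measure, and
prove a strong law of large numbers and an invariance principle. No smallness,
ellipticity or ballisticity condition is imposed. The proof combines an induction
over scales, similar in form to the infrared iteration of \cite{BBP}, with the
strong Rayleigh property.
\end{abstract}

\tableofcontents

\section{Introduction and Main Result}

\subsection{Probes, Steady States, and Slow Modes}

A probe moving through a fluid is described by its position $X_t$ and by the
configuration $\eta_t$ of the fluid as seen from $X_t$. The latter is a Markov
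process, with generator $\cL$, say. Let $\nu$ be the law of the undisturbed
fluid. If $\eta_t$ has an ergodic invariant measure $\mu=h\nu$ with $h>0$, then
$X_t/t$ converges to the $\mu$-average of the local drift. We call such a
measure a \emph{steady state}.

In equilibrium $h=1$. For a driven probe $h$ is not explicit, and has to be
found from
\begin{equation}
\cL^*h=0 .
\end{equation}
If the fluid has a spectral gap and the coupling is weak, this is a problem of
regular perturbation theory. A conserved density removes the gap, since a
fluctuation of wave vector $k$ relaxes at a rate of order $|k|^2$. One then
looks for an eigenvector of a non-self-adjoint operator at the edge of a
continuum of soft modes. The construction of resonances for an atom coupled to
massless photons \cite{BBP} meets the same obstruction.

\subsection{Driven Tracers and Walks on the Exclusion Process}

Let $d\ge3$ and $0<\rho<1$. We treat two cases together.
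\begin{itemize}
\item[(T)] The probe is a \emph{tracer} that occupies a site, and
$\VV=\ZZ^d\setminus\{0\}$.
\item[(W)] The probe is a \emph{walker} that does not affect the medium, and
$\VV=\ZZ^d$.
\end{itemize}
Let $\nu$ be the Bernoulli measure of density $\rho$ on $\{0,1\}^\VV$. For
$z\neq0$ put $(\theta_z\eta)(x)=\eta(x+z)$, except that
$(\theta_z\eta)(-z)=\eta(z)$ in case (T). Fix a finite window
$\Lambda\subset\VV$ and a number $M>0$. Let $c_z\ge0$,
$z\in\Lambda\setminus\{0\}$, be functions of $\eta|_\Lambda$ with
$\sum_zc_z\le M$. The generator is
\begin{equation}\label{gen}
\cL f(\eta)=\sum_{\substack{\{x,y\}\subset\VV\\|x-y|=1}}
\big[f(\eta^{xy})-f(\eta)\big]
+\sum_zc_z(\eta)\big[f(\theta_z\eta)-f(\eta)\big],
\end{equation}
where $\eta^{xy}$ is $\eta$ with the values at $x$ and $y$ exchanged. The
position $X_t$ is the sum of the jumps $z$ made up to time $t$. We write
$\sP_t$ for the semigroup, and $\PP_\pi$, $\EE_\pi$ for the law and the
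expectation when $\eta_0$ has distribution $\pi$. The tracer driven by a force
$F$ is case (T) with
\begin{equation}\label{driven}
c_z(\eta)=e^{F\cdot z}\,(1-\eta(z)),\qquad |z|=1 .
\end{equation}

When the tagged particle has the same rates as all other particles, $\nu$ is
invariant. The limit theorems of \cite{KV,Sa,Va,SVY} start from this fact, which
fails for \eqref{driven} if $F\ne0$. On $\ZZ$ the driven tracer is caged and
moves on the scale $\sqrt t$ \cite{LOV}. For $d\ge3$, Loulakis \cite{Lo} proved
the Einstein relation in a form that does not require a velocity to exist. To
our knowledge, the existence of the velocity and the central limit theorem have
remained open in these dimensions, even for small $F\neq0$.

In case (W), the general theories assume mixing that is uniform in the initial
configuration \cite{AHR,RV}, or a spectral gap \cite{ABF}. The exclusion process
has neither. On $\ZZ$, limit theorems were obtained in perturbative regimes in
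\cite{ASV,HS} and beyond them in \cite{HKT,CKR}; the last two works use the
order of the line. In higher dimensions, the closest results we know concern a
medium of \emph{independent} particles. There \cite{BHSST} treats a ballistic
regime at high density, and Bethuelsen and V\"ollering \cite{BV24} prove, at
every density, a law of large numbers for $d\ge5$ and a central limit theorem
for $d\ge9$.

Our main result covers (T) and (W) for all $d\ge3$ and all rates. We denote the
total variation norm of a signed measure by $\|\cdot\|$.

\begin{theorem}\label{main}
There are an absolute constant $\vartheta>0$ and a constant
$C=C(d,\rho,\Lambda,M)$ such that the following holds.
\begin{itemize}
\item[(i)] There is an invariant probability measure $\mu$, equivalent to $\nu$,
with $\|\nu\sP_t-\mu\|\le Ct^{-\vartheta}$ for $t\ge1$. Moreover,
$\|\pi\sP_t-\mu\|\to0$ for every probability measure $\pi\ll\nu$.
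\item[(ii)] Let $v=\sum_zz\,\mu(c_z)$. Then $X_t/t\to v$ holds $\PP_\nu$-almost
surely, and $|\EE_\nu X_t-vt|\le Ct^{1/2-\vartheta}$ for $t\ge1$.
\item[(iii)] There is a matrix $\Sigma\ge0$ such that, under $\PP_\pi$ for every
$\pi\ll\nu$, the processes $n^{-1/2}(X_{nt}-ntv)_{t\ge0}$ converge in law, in
the Skorokhod topology, to Brownian motion with covariance $\Sigma$.
\item[(iv)] $\mu$ (in total variation), $v$ and $\Sigma$ depend continuously on
the rates.
\end{itemize}
\end{theorem}

For \eqref{driven} with $F=0$ the matrix $\Sigma$ is positive definite
\cite{KV}, and by (iv) it remains so for small $F$. We do not prove that
$\Sigma$ is invertible in general; the hypotheses allow a probe that never
moves. The exponent $\vartheta$ is far from optimal, and we make no claim for
$d\le2$.

\subsection{Strategy of the Proof and Outline of the Paper}

Our argument has parallels with the scheme of Bach, Ballesteros and Pizzo \cite{BBP}, which builds on
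\cite{Pi}. They first change the representation, so that the soft modes couple
with a strength that is a positive power of their scale. They then lower an
infrared cutoff geometrically and estimate each new shell of modes with the
resolvent bound from the previous step. That bound may deteriorate at every
step, because the power gain outweighs the loss. We cast our induction in a similar
form, although we use none of the theorems of \cite{BBP}.

Our change of representation replaces $\eta_t$ by its conditional law $\pi_t$,
given what the probe has seen. The coupling then enters through martingale
increments. The measure $\pi_t$ is strongly Rayleigh, which bounds these
increments however strong the coupling is. As a result, the shell of
observations of age about $u$ changes the mean and the covariance of $\pi_t$ by
a negative power of $u$. For strongly Rayleigh measures, these two moments
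control the distance to $\nu$ in total variation.

Our infrared cutoff is a time $T_n=2^n$ after which the medium is resampled. The
regularized process has a velocity $v_n$, which plays the role of the
regularized eigenvalue. A bound on the variance of $X_{T_n}$ plays the role of
the resolvent bound. At scale $T_n$ we treat a small power of $T_n$ many
coordinates exactly, and estimate the others by the variance bound, with a gain
$T_n^{-\vartheta}$. This yields the variance bound at the next scale.

Several ideas are borrowed. The theory of strongly Rayleigh measures is
due to Borcea, Br\"and\'en and Liggett \cite{BBL}. Conditioning the medium on
the history of the walker appears in \cite{BV16}. Revealing coordinates while
following the covariance is a localization scheme in the sense of \cite{CE}.
Inequality \eqref{hyper} is a sign condition on Cayley's hyperdeterminant, whose
expression in cumulants is given in \cite{SZ}. Section~\ref{S5} uses a weighted
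form of Harris' argument, see \cite{HM}, and the dyadic recursion in
Section~\ref{S6} resembles the one in \cite{PU}.

Section~\ref{S2} constructs the process and the conditional state.
Sections~\ref{S3} and~\ref{S4} state the estimates on strongly Rayleigh measures
and on the conditional state. Their proofs are deferred to Sections~\ref{S7}
and~\ref{S8}. Section~\ref{S5} treats a single scale. Section~\ref{S6} contains
the induction and the proof of Theorem~\ref{main}. Heat kernel bounds are
collected in the appendix.

\section{Definition of the Model}\label{S2}

\subsection{The Medium}

Put independent Poisson clocks of rate one on the edges of $\ZZ^d$, and exchange
the contents of the two endpoints whenever a clock rings. This defines random
permutations $\phi_u$ of $\ZZ^d$. For functions $f$ of one site and functions
$F$ of two distinct sites, let
\begin{equation}
P_uf(x)=\EE f(\phi_ux),\qquad P^{(2)}_uF(x,y)=\EE F(\phi_ux,\phi_uy).
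\end{equation}
We set $F(x,x)=0$. The operators $R_u$ and $R_u^{(2)}$ are defined in the same
way, using only the edges inside $\VV$. The first sum in \eqref{gen} generates
the exclusion semigroup $\sP^0_t$ on $\{0,1\}^\VV$. The measure $\nu$ is
invariant and ergodic for it \cite{Li}.

\subsection{The Probe}

Let $t_1<t_2<\cdots$ be an independent Poisson process of rate $M$. At each
\emph{inspection time} $t_j$ the probe reads the sites of $\Lambda$, one after
the other. It then jumps by $z$ with probability $c_z/M$, and stays where it is
with the remaining probability. Between inspections $\eta_t$ evolves by
$\sP^0$. This gives the process with generator \eqref{gen}. The displacement
during any time interval is at most a constant times the number of inspections
in it.

In the laboratory frame, the medium in case (W) is an ordinary exclusion
process. In case (T) the edges at $X_t$ are switched off, and a jump by $z$
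exchanges the contents of $X_t$ and $X_t+z$.

\subsection{The Conditional State}

Let $\cF_t$ be generated by the inspection times up to $t$, the values read at
these times, and the jumps made. Let $\pi_t$ be the conditional law of $\eta_t$
given $\cF_t$, so that $\pi_0=\pi$ under $\PP_\pi$. Between inspections $\pi_t$
evolves by $\sP^0$. At an inspection it is conditioned on the values read, and
then mapped by $\theta_z$ if the probe jumps by $z$. Given $\cF_t$, the future of
the process has law $\PP_{\pi_t}$. In particular,
\begin{equation}\label{mix}
\pi\sP_t=\EE_\pi[\pi_t].
\end{equation}

\subsection{Constants and Norms}

We fix the exponents
\begin{equation}
p=\tfrac74,\quad q=\tfrac95,\quad \kappa=\tfrac9{14},\quad
\beta=\tfrac1{20},\quad a=\tfrac3\beta,\quad \gamma=\tfrac1{40},\quad
Q=\tfrac{4a}\gamma,\quad \vartheta=\tfrac{\gamma}{8a}.
\end{equation}
All constants depend only on $d,\rho,\Lambda,M$, and on the order of a moment
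where this is indicated. We write $\|\cdot\|_r$ for $\ell^r$-norms in one or two
variables, and
\begin{equation}
\la F\ra(x)=\|F(x,\cdot)\|_2,\qquad \|F\|_{r,2}=\|\la F\ra\|_r .
\end{equation}

\section{Estimates for Strongly Rayleigh Measures}\label{S3}

The proofs for this section are given in Section~\ref{S7}.

A probability measure $\pi$ on $\{0,1\}^S$, with $S$ finite, is \emph{strongly
Rayleigh} if the polynomial $G(u)=\pi\big(\prod_xu_x^{\eta(x)}\big)$ does not
vanish when all $u_x$ have positive imaginary part. For countable $S$ this is
required of all finite marginals. We use three published facts.
\begin{itemize}
\item[(SR1)] Product measures are strongly Rayleigh. The property is preserved
by taking marginals, by relabelling sites, by conditioning on the value at a
site, and by every symmetric exclusion semigroup with bounded total rate per
site \cite{BBL}.
\item[(SR2)] If $S$ is finite and $\pi$ is strongly Rayleigh, then
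$\partial_xG\,\partial_yG\ge G\,\partial_x\partial_yG$ at all real points, for
$x\ne y$ \cite{Br,BBL}.
\item[(SR3)] A strongly Rayleigh measure on a finite set is a marginal of a
strongly Rayleigh measure, on a larger finite set, whose total number of
particles is not random \cite[Theorem 4.2]{BBL}.
\end{itemize}

\begin{definition}
A \emph{state} is a strongly Rayleigh measure $\pi$ on $\{0,1\}^\VV$. We
associate with it the functions
\begin{equation}
m(x)=\pi(\eta(x))-\rho,\qquad
D(x,y)=-\Cov_\pi(\eta(x),\eta(y))\quad(x\ne y),
\end{equation}
extended by zero to the diagonal and, in case (T), to the site of the tracer.
For an event $A$ we write $\pi_A=\pi(\,\cdot\,|A)$.
\end{definition}

By (SR1), if $\pi$ is a state, then so is $\pi_t$. The first lemma describes the
effect of reading one site $z$. Let $s_z^2$ be the variance of $\eta(z)$, and
put $\bar\eta(x)=\eta(x)-\pi(\eta(x))$. Let
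$K(x,y)=\pi(\bar\eta(x)\bar\eta(y)\bar\eta(z))$ if $x,y,z$ are distinct, and
$K(x,y)=0$ otherwise.

\begin{lemma}\label{read}
For every state, $D\ge0$ and
\begin{gather}
\sum_yD(z,y)\le s_z^2\le\tfrac14,\label{row}\\
K(x,y)^2\le4D(x,y)D(x,z)D(y,z).\label{hyper}
\end{gather}
Suppose that $s_z>0$, and put $\zeta=\bar\eta(z)/s_z^2$. Let $m',D'$ belong to
the conditional law given $\eta(z)$. For distinct $x,y,z$,
\begin{equation}\label{update}
m'(x)=m(x)-\zeta D(x,z),\qquad
D'(x,y)=D(x,y)-\zeta K(x,y)+\zeta^2D(x,z)D(y,z).
\end{equation}
Furthermore, $m'-m=\xi$ and $D'-D=\Xi+\Theta$, where $\xi$ and $\Xi$ have mean
zero, and
\begin{equation}\label{incr}
\|\xi\|_1\le2,\qquad\|\Xi\|_{1,2}\le1,\qquad\|\Theta\|_1\le2 .
\end{equation}
\end{lemma}

If $s_z=0$, reading the site changes nothing.

The next statement compares a state with $\nu$. Its content is that the
difference is carried by $N$ coordinates, up to an error that is a negative
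power of $N$.

\begin{proposition}\label{split}
There is $\eps_*>0$ with the following property. Let $\pi$ be a state with
\begin{equation}\label{quiet}
\|m\|_q+\|D\|_{q,2}\le\eps_* ,
\end{equation}
and let $N\ge1$ be an integer. Then
\begin{equation}\label{spliteq}
\pi-\nu=\sum_A\alpha_A\pi_A-\sum_A\alpha'_A\nu_A+h\nu+\varrho .
\end{equation}
Here $A$ runs over finitely many events of positive $\pi$-probability, each of
which prescribes the values at no more than $N$ sites. The weights are
nonnegative, and $\sum_A\alpha_A=\sum_A\alpha'_A\le\frac18$. The signed measures
$h\nu$ and $\varrho$ have total mass zero, and
\begin{equation}
\|h\|_{L^2(\nu)}\le CN^{-\gamma/2},\qquad\|\varrho\|\le2N^{-\gamma Q}.
\end{equation}
\end{proposition}

We call a state \emph{quiet} if it satisfies \eqref{quiet}.

\section{Estimates for the Conditional State}\label{S4}

The proofs for this section are given in Section~\ref{S8}. We measure how much
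of a disturbance survives diffusion for a time $u$.

\begin{definition}
For a state $\pi$, let
\begin{equation}
[m]=\sup_{u\ge0}(1+u)^\beta\|P_um\|_p,\qquad
[D]=\sup_{u\ge0}(1+u)^\beta\|P^{(2)}_uD\|_{p,2},
\end{equation}
and $\cW(\pi)=1+[m]+[D]^{1/3}$.
\end{definition}

These quantities are translation invariant, so they do not depend on the frame.
Note that $\cW(\nu)=1$.

\begin{proposition}\label{weight}
There are $g,\delta_0>0$ such that the following holds for every state $\pi$
with $\cW(\pi)<\infty$.
\begin{itemize}
\item[(a)] If $A$ prescribes the values at no more than $N$ sites and
$\pi(A)>0$, then $\cW(\pi_A)\le\cW(\pi)+CN$.
\item[(b)] For every $t\ge0$ there is a random variable $Z_t\ge0$ with
\begin{equation}
\cW(\pi_t)\le\cW(\pi)+C\,\cW(\pi)^{2/3}+Z_t,\qquad
\EE_\pi Z_t^k\le C_k\quad\text{for all }k\ge1 .
\end{equation}
\item[(c)] If $t\ge\cW(\pi)^a+g$, then
$\PP_\pi(\pi_t\text{ is quiet})\ge\delta_0$.
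\end{itemize}
\end{proposition}

\section{Loss of Memory at a Fixed Infrared Scale}\label{S5}

For a signed measure $\sigma$ of total mass zero, define the seminorms
\begin{equation}
|\sigma|^{(1)}_t=\Big|\int\EE_\eta[X_t]\,\sigma(d\eta)\Big|,\qquad
|\sigma|^{(2)}_t=\int_0^t\|\sigma\sP_s\|\,ds .
\end{equation}
Correspondingly, put
\begin{equation}
V^{(1)}(T)=\sup_{t\le T}\|X_t-\EE_\nu X_t\|_{L^2(\PP_\nu)},\qquad
V^{(2)}(T)=T .
\end{equation}
In this section we drop the superscript, since the argument is the same for
both. For $t\le T$, $s\ge0$ and $\nu(h)=0$ we have
\begin{gather}
|\sigma|_t\le Ct\|\sigma\|,\qquad
|h\nu|_t\le V(T)\|h\|_{L^2(\nu)},\label{semi1}\\
|\sigma|_t\le Cs\|\sigma\|+|\sigma\sP_s|_{(t-s)_+}.\label{semi2}
\end{gather}
These follow from $|\EE_\eta X_t|\le Ct$, the Cauchy--Schwarz inequality and the
Markov property.

\begin{theorem}\label{scale}
For all states $\pi,\pi'$, all $T\ge1$ and all $t\le T$,
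\begin{equation}
|\pi-\pi'|_t\le
C\big(\cW(\pi)^a+\cW(\pi')^a+T^{1/4}+T^{-\vartheta}V(T)\big).
\end{equation}
\end{theorem}

\begin{proof}
Fix $T$, and let $N=\lceil T^{1/(4a)}\rceil$. Then $N^a\le CT^{1/4}$,
$N^{-\gamma/2}\le T^{-\vartheta}$ and $TN^{-\gamma Q}\le1$. By \eqref{semi1},
the last two terms of \eqref{spliteq} satisfy
\[
|h\nu+\varrho|_t\le\mathcal R:=C\big(T^{-\vartheta}V(T)+1\big)
\qquad(t\le T).
\]
Write $\Omega=\cW(\pi)^a+\cW(\pi')^a$. For a constant $B_1$ to be chosen below,
let $B\ge0$ be the smallest number such that
\begin{equation}\label{ansatz}
|\pi-\pi'|_t\le B+B_1\Omega
\end{equation}
for all $t\le T$ and all pairs of states with $\Omega<\infty$. By \eqref{semi1},
$B$ is finite.

Run two independent copies of the process, started from $\pi$ and $\pi'$, for
the time $s=\Omega+g$. By \eqref{mix} and \eqref{semi2}, with $t'=(t-s)_+$,
\begin{equation}\label{run}
|\pi-\pi'|_t\le C_1\Omega+\EE\,|\pi_s-\pi'_s|_{t'} ,
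\end{equation}
where $C_1$ does not depend on $B_1$. Let $\mathcal E$ be the event that $\pi_s$
and $\pi'_s$ are both quiet. By Proposition~\ref{weight}(c), its probability is
at least $\delta:=\delta_0^2$. Put $\Omega_s=\cW(\pi_s)^a+\cW(\pi_s')^a$.
Proposition~\ref{weight}(b) and Young's inequality give
\begin{equation}\label{Oms}
\Omega_s\le(1+\delta/4)\,\Omega+Z,\qquad Z\ge0,\quad\EE Z\le C .
\end{equation}

On $\mathcal E$, apply Proposition~\ref{split} to $\pi_s$. The first two terms
of \eqref{spliteq} form a combination of differences $(\pi_s)_A-\nu_{A'}$, with
nonnegative coefficients of sum at most $\frac18$. By
Proposition~\ref{weight}(a),
\[
\cW((\pi_s)_A)^a+\cW(\nu_{A'})^a\le2\cW(\pi_s)^a+CN^a .
\]
Hence \eqref{ansatz} gives
\[
|\pi_s-\nu|_{t'}\le
\tfrac18\big(B+2B_1\cW(\pi_s)^a\big)+CB_1N^a+\mathcal R .
\]
The same holds for $\pi'_s$. Off $\mathcal E$ we use \eqref{ansatz} directly. In
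both cases,
\[
|\pi_s-\pi'_s|_{t'}\le
\big(1-\tfrac34\mathbf 1_{\mathcal E}\big)(B+B_1\Omega_s)
+CB_1N^a+2\mathcal R .
\]
We insert \eqref{Oms}, take the expectation, and use
$(1-\frac34\delta)(1+\frac14\delta)\le1-\frac12\delta$. Then \eqref{run} becomes
\[
|\pi-\pi'|_t\le\big(1-\tfrac34\delta\big)B
+\big(C_1+(1-\tfrac12\delta)B_1\big)\Omega+CB_1N^a+2\mathcal R .
\]
Choose $B_1=2C_1/\delta$, so that the coefficient of $\Omega$ equals $B_1$. The
minimality of $B$ now implies $B\le(1-\frac34\delta)B+CN^a+2\mathcal R$. Thus
$B\le C(N^a+\mathcal R)$, which proves the theorem.
\end{proof}

\section{The Non-Regularized Process: The Infrared Limit}\label{S6}

\subsection{The Sequence of Infrared-Regularized Processes}

Let $T_n=2^n$ and $\bar x(t)=\EE_\nu X_t$. In the $n$-th regularized process,
the medium is replaced by a fresh sample of $\nu$ at every multiple of $T_n$.
The displacements between these times are independent and identically
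distributed, so the velocity is
\begin{equation}
v_n=\bar x(T_n)/T_n .
\end{equation}
We compare this process with the true one by means of
\begin{align}
U_n&=\sup_{s\ge0,\ t\le T_n}
\big\|X_{s+t}-X_s-\bar x(t)\big\|_{L^2(\PP_\nu)},\\
\Delta_n&=\sup_{s\ge0,\ t\le T_n}
\big\|\EE_\nu[X_{s+t}-X_s\,|\,\cF_s]-\bar x(t)\big\|_{L^2(\PP_\nu)} .
\end{align}
The random vector in the definition of $\Delta_n$ has length
$|\pi_s-\nu|^{(1)}_t$. Proposition~\ref{weight}(b) gives
\begin{equation}\label{Wmom}
\sup_{s\ge0}\EE_\nu\cW(\pi_s)^{2a}\le C .
\end{equation}
Since $V^{(1)}(T_n)\le U_n$, Theorem~\ref{scale} yields a constant $C_*$ with
\begin{equation}\label{Delta}
\Delta_n\le C_*\big(T_n^{1/4}+T_n^{-\vartheta}U_n\big).
\end{equation}

\subsection{Inductive Scheme}

\subsubsection{Induction Basis}

The number of inspections in a unit time interval is a Poisson variable. Hence
$U_0\le C^{(0)}$ for a constant $C^{(0)}\ge1$.

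\subsubsection{Induction Hypothesis}

We assume that, for some $n\ge0$ and some $C^{(n)}\ge1$,
\begin{equation}\label{IH}
U_n\le C^{(n)}T_n^{1/2}.
\end{equation}

\subsubsection{Induction Step}

\begin{theorem}\label{step}
Suppose that \eqref{IH} holds. Then it holds at level $n+1$ with
$C^{(n+1)}=(1+4C_*T_n^{-\vartheta})\,C^{(n)}$. Furthermore,
\begin{equation}\label{stepeq}
\Delta_n\le2C_*C^{(n)}T_n^{1/2-\vartheta},\qquad
|v_{n+1}-v_n|\le C_*C^{(n)}T_n^{-1/2-\vartheta}.
\end{equation}
\end{theorem}

\begin{proof}
The bound on $\Delta_n$ follows from \eqref{Delta} and \eqref{IH}. Let
$t\le T_n$. Taking $s=t$ and averaging in the definition of $\Delta_n$, we get
\begin{equation}\label{double}
|\bar x(2t)-2\bar x(t)|\le\Delta_n .
\end{equation}
For $t=T_n$ this is the second bound in \eqref{stepeq}. Next, let $s\ge0$ and
\[
I_1=X_{s+t}-X_s-\bar x(t),\qquad I_2=X_{s+2t}-X_{s+t}-\bar x(t),\qquad
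J=\EE_\nu[I_2\,|\,\cF_{s+t}].
\]
The vectors $I_1$ and $I_2-J$ are orthogonal in $L^2(\PP_\nu)$, and each has
norm at most $U_n$. The norm of $J$ is at most $\Delta_n$. Together with
\eqref{double}, this gives $U_{n+1}\le\sqrt2\,U_n+2\Delta_n$, and the assertion
follows.
\end{proof}

Since $\sum_nT_n^{-\vartheta}<\infty$, the constants $C^{(n)}$ are bounded.
Therefore the velocities $v_n$ converge, and
\begin{equation}\label{Dfinal}
\Delta_n\le CT_n^{1/2-\vartheta}\qquad(n\ge0).
\end{equation}

\subsection{Proof of Theorem~\ref{main}}

\subsubsection{Existence and Uniqueness of the Steady State}

The function $t\mapsto\|\sigma\sP_t\|$ is nonincreasing, so
$\|\sigma\sP_t\|\le t^{-1}|\sigma|_t^{(2)}$. Theorem~\ref{scale} gives, for every
state $\pi$ and $t\ge1$,
\begin{equation}\label{TV}
\|\pi\sP_t-\nu\sP_t\|\le C\big(t^{-1}\cW(\pi)^a+t^{-\vartheta}\big).
\end{equation}
Apply this to $\pi_s$, and use \eqref{mix} and \eqref{Wmom}. We find
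$\|\nu\sP_{s+t}-\nu\sP_t\|\le Ct^{-\vartheta}$ for all $s\ge0$. Thus $\nu\sP_t$
converges in total variation, at the stated rate, to a probability measure
$\mu$, which is invariant.

Fix the inspection times up to $t$, and prescribe the jumps of the probe. The
resulting map $\eta_0\mapsto\eta_t$ is a random relabelling of sites that is
independent of $\eta_0$, so it preserves $\nu$. There are finitely many
prescriptions for given inspection times. Hence $\nu\sP_t\ll\nu$, and therefore
$\mu\ll\nu$.

Let $E=\{d\mu/d\nu=0\}$. Restricting to the event that there is no inspection,
we see that $\mu=\mu\sP_t\ge e^{-Mt}\mu\sP^0_t$. Thus
$\nu(\mathbf 1_{E^c}\sP_t^0\mathbf 1_E)=0$ for all $t$, so $E$ is invariant under
the stationary exclusion process. By ergodicity $\nu(E)=0$, and $\mu$ is
equivalent to $\nu$.

By \eqref{TV} and Proposition~\ref{weight}(a), $\nu_A\sP_t\to\mu$ for every event
$A$ that prescribes finitely many values. The indicators of such events span a
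dense subspace of $L^1(\nu)$. This proves (i).

\subsubsection{The Law of Large Numbers}

We have $\bar x(t)=\int_0^t\sum_zz\,(\nu\sP_s)(c_z)\,ds$, so $\bar x(t)/t\to v$
by (i). In particular, $v=\lim_nv_n$. By \eqref{double} and \eqref{Dfinal},
$|\bar x(2t)-2\bar x(t)|\le Ct^{1/2-\vartheta}$ for $t\ge1$. Telescoping along
the sequence $2^kt$ gives
\begin{equation}\label{mean}
|\bar x(t)-vt|\le Ct^{1/2-\vartheta}.
\end{equation}

Under $\PP_\mu$ the increments $W_k=X_k-X_{k-1}-v$ are stationary and centred.
They are also mixing. Indeed, conditioning on an event that depends on
$W_1,\dots,W_j$ gives $\eta_j$ a law that is absolutely continuous with respect
to $\nu$, and (i) applies to it. Birkhoff's theorem gives $X_k/k\to v$ almost
surely under $\PP_\mu$, and hence under $\PP_\nu$. The displacement within
$[k,k+1]$ is dominated by a multiple of a Poisson variable, so its maximum over
$k\le n$ is almost surely $O(\log n)$. This proves (ii).

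\subsubsection{The Invariance Principle}

Extend $(W_k)$ to a two-sided stationary sequence. Let
$\cG_0=\sigma(W_k:k\le0)$ and $S_n=W_1+\dots+W_n$. We claim that
\begin{equation}\label{MW}
\big\|\EE[S_n\,|\,\cG_0]\big\|_{L^2}\le Cn^{1/2-\vartheta}.
\end{equation}
Let $f$ be a bounded vector-valued function of finitely many $W_k$ with $k\le0$.
For a large integer $s$, let $f_s$ be the same function of the increments
preceding time $s$ under $\PP_\nu$. It is $\cF_s$-measurable. By (i), and because
the increments have bounded second moments,
\[
\EE[f\cdot S_n]=\lim_{s\to\infty}\EE_\nu\big[f_s\cdot(X_{s+n}-X_s-nv)\big],
\qquad
\|f\|_{L^2}=\lim_{s\to\infty}\|f_s\|_{L^2(\PP_\nu)} .
\]
By \eqref{Dfinal} and \eqref{mean},
$|\EE[f\cdot S_n]|\le Cn^{1/2-\vartheta}\|f\|_{L^2}$. Such $f$ are dense in
$L^2(\cG_0)$, so \eqref{MW} follows.

We now use the following result. Suppose that a centred, square integrable,
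stationary and ergodic sequence satisfies
$\sum_nn^{-3/2}\|\EE[S_n|\cG_0]\|_{L^2}<\infty$. Then there is a martingale with
stationary, ergodic, square integrable increments that differs from $S_n$ by
$o(\sqrt n)$ in $L^2$ \cite{MW}, and the rescaled partial sum processes are tight
with continuous limits \cite{PU}. By \eqref{MW} this applies to each component,
with the common filtration of the vector sequence. The martingale central limit
theorem then gives (iii) under $\PP_\mu$, with
$\ell\cdot\Sigma\ell=\lim_nn^{-1}\EE(\ell\cdot S_n)^2$.

For $\pi\ll\nu$, the law of $(X_{s+t}-X_s)_{t\ge0}$ under $\PP_\pi$ is within
$\|\pi\sP_s-\mu\|$ of its law under $\PP_\mu$. The interval $[0,s]$ does not
contribute to the scaling limit. Letting $s\to\infty$ proves (iii).

\subsubsection{Dependence on the Rates}

Two probes with rates $c$ and $c'$ can be coupled so that they agree up to time
$t$, except on an event of probability at most $Ct\max_{z,\eta}|c_z-c'_z|$. Thus
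$\nu\sP_t$ is continuous in the rates. The convergence in (i) is uniform in the
rates, so $\mu$ and $v$ are continuous. For fixed $n$ and a unit vector $\ell$,
the number $b_n=T_n^{-1/2}\|\ell\cdot S_{T_n}\|_{L^2}$ is then continuous as
well. The orthogonal decomposition in the proof of Theorem~\ref{step}, together
with \eqref{MW}, gives $|b_{n+1}-b_n|\le CT_n^{-\vartheta}$. Hence
$b_n^2\to\ell\cdot\Sigma\ell$ uniformly in the rates. This proves (iv).\qed

\section{Proofs of Section~\ref{S3}}\label{S7}

\subsection{Proof of Lemma~\ref{read}}

Apply (SR2) to the marginal on $\{x,y,z\}$ at $u_x=u_y=1$. With
$f=u_z^{\eta(z)}$ it reads
\[
\pi(f\eta(x))\,\pi(f\eta(y))-\pi(f)\,\pi(f\eta(x)\eta(y))\ge0 .
\]
By homogeneity and continuity, this holds for every real function $f$ of
$\eta(z)$. The left side does not change if constants are added to $\eta(x)$ and
$\eta(y)$. We centre these two variables and take $f=1+t\bar\eta(z)$. This gives
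\[
t^2D(x,z)D(y,z)-tK(x,y)+D(x,y)\ge0\qquad\text{for all real }t .
\]
At $t=0$ we obtain $D\ge0$. The condition on the discriminant is \eqref{hyper}.

If the number of particles is not random, then $\sum_yD(z,y)=s_z^2$. By (SR3) and
$D\ge0$, the inequality in \eqref{row} holds for every finite marginal, and hence
in general.

Since $\eta(z)$ takes only two values, every bounded $f$ satisfies
\[
\pi(f\,|\,\eta(z))=\pi(f)+\zeta\,\Cov_\pi(f,\eta(z)).
\]
The choices $f=\eta(x)$ and $f=\bar\eta(x)\bar\eta(y)$ give \eqref{update}. We
also get $\xi(x)=\zeta\Cov_\pi(\eta(x),\eta(z))$ for all $x$. As
$|\zeta|\le s_z^{-2}$, \eqref{row} implies $\|\xi\|_1\le2$.

Put $\Xi=-\zeta K$. The remainder $\Theta$ consists of the last term of
\eqref{update}, whose $\ell^1$-norm is at most $1$, and of the removal of row and
column $z$, whose $\ell^1$-norm is at most $\frac12$. Finally, by \eqref{hyper},
the Cauchy--Schwarz inequality and \eqref{row},
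\begin{align*}
\|K\|_{1,2}&\le2\sum_xD(x,z)^{1/2}\Big(\sum_yD(x,y)D(y,z)\Big)^{1/2}\\
&\le2s_z\Big(\sum_{x,y}D(x,y)D(y,z)\Big)^{1/2}\le s_z^2 .
\end{align*}
Hence $\|\Xi\|_{1,2}\le1$.\qed

\subsection{Revealing All Sites}

Let $\pi$ be a strongly Rayleigh measure on a countable set of sites
$z_1,z_2,\dots$, and let $w\ge1$ be a weight on this set. Let $m^k,D^k$ belong to
the conditional law of the remaining sites, given $\eta(z_1),\dots,\eta(z_k)$.
On the remaining sites, put
\[
\tilde m^k(x)=\sqrt{w(x)}\,m^k(x),\qquad
\tilde D^k(x,y)=\sqrt{w(x)w(y)}\,D^k(x,y).
\]
For a constant $\lambda\ge1$, define
\begin{equation}
Y_k=\sum_{j\le k}w(z_j)\,m^{j-1}(z_j)^2
+\|\tilde m^k\|_2^2+\lambda\|\tilde D^k\|_2^2 .
\end{equation}
For $\eps>0$, let $\tau$ be the first $k$ with $Y_k>\eps$, and $\tau=\infty$ if
there is none. Let $\pi^\tau$ be the measure that samples $\eta(z_k)$ with the
conditional probabilities of $\pi$ for $k\le\tau$, and independently with density
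$\rho$ for $k>\tau$.

\begin{lemma}\label{reveal}
There are $\lambda\ge1$ and $\eps_0>0$, depending only on $\rho$, with the
following property. If $0<\eps\le\eps_0$ and $Y_0\le\eps$, then
\begin{equation}
\pi(\tau<\infty)\le(Y_0/\eps)^Q,\qquad
\|\pi-\pi^\tau\|\le2(Y_0/\eps)^Q .
\end{equation}
Moreover, $\pi^\tau=h\nu$ with $\|h-1\|_{L^2(\nu)}^2\le C\eps$.
\end{lemma}

\begin{proof}
We require $\eps_0\le1/\lambda$ and
$\sqrt{\eps_0}\le\frac12\min(\rho,1-\rho)$. Consider one step, with
$Y=Y_k\le\eps_0$ and $z=z_{k+1}$, and drop the index $k$. Since
$m(z)^2\le\eps_0$, both values of $\eta(z)$ have probability bounded below. Hence
$|\zeta|\le C$. In this proof $C$ depends only on $\rho$, and not on $\lambda$.

Let
\[
b=\|\tilde D(z,\cdot)\|_2,\qquad
\omega=\|\tilde D\|_2,\qquad
f=\sqrt w\,D(z,\cdot),\qquad
\tilde K(x,y)=\sqrt{w(x)w(y)}\,K(x,y).
\]
Then $\|f\|_2\le b\le\omega$, $\lambda\omega^2\le Y$ and
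$\lambda\omega\le\sqrt{\lambda Y}\le1$. By \eqref{hyper},
\[
\|\tilde K\|_2^2\le4\sum_{x,y}f(x)\tilde D(x,y)f(y)\le4\omega b^2 .
\]
Denote by $\tilde m^\circ$ and $\tilde D^\circ$ the restrictions to the sites
other than $z$. By \eqref{update}, the new functions are
$\tilde m^\circ-\zeta f$ and the off-diagonal part of
$\tilde D^\circ-\zeta\tilde K+\zeta^2f\otimes f$. The term $w(z)m(z)^2$ moves
into the first sum in $Y_{k+1}$, while
$\|\tilde D^\circ\|_2^2=\omega^2-2b^2$. Expanding the squares, we find
\[
Y_{k+1}\le Y-2\lambda b^2+\zeta L+Cb^2+C\lambda(\omega b^2+b^4),
\qquad
L=-2\la\tilde m^\circ,f\ra-2\lambda\la\tilde D^\circ,\tilde K\ra .
\]
Here $\lambda(\omega b^2+b^4)\le2b^2$, and
\[
|L|\le2\sqrt Y\,b+4\lambda\omega^{3/2}b\le6\sqrt Y\,b .
\]
For large $\lambda$, therefore, $Y_{k+1}\le Y-\lambda b^2+\zeta L$. The number
$L$ is determined by the first $k$ values, and $\zeta$ is bounded with
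conditional mean zero. Suppose that $Y>0$. By $1+x\le e^x$ and Hoeffding's lemma,
\[
\pi\big(Y_{k+1}^Q\,\big|\,\eta(z_1),\dots,\eta(z_k)\big)
\le Y^Q\exp\Big(\frac{(CQ^2-\lambda Q)\,b^2}{Y}\Big)\le Y^Q,
\]
provided $\lambda\ge CQ$. If $Y=0$, then $Y_{k+1}=0$. Thus $Y_{k\wedge\tau}^Q$ is
a nonnegative supermartingale, and the maximal inequality bounds
$\pi(\tau<\infty)$. The measures $\pi$ and $\pi^\tau$ agree on subsets of
$\{\tau=\infty\}$, which gives the second bound.

Put $\chi=\rho(1-\rho)$. On the first $k$ coordinates, the density of $\pi^\tau$
with respect to $\nu$ is
\[
h_k=\prod_{j\le k\wedge\tau}
\Big(1+\chi^{-1}m^{j-1}(z_j)\,\big(\eta(z_j)-\rho\big)\Big).
\]
The process
$h_k^2\prod_{j\le k\wedge\tau}\big(1+\chi^{-1}m^{j-1}(z_j)^2\big)^{-1}$ is a
$\nu$-martingale. For $1\le k\le\tau$ we have
$\sum_{j\le k}m^{j-1}(z_j)^2\le Y_{k-1}\le\eps$. Hence
$\nu(h_k^2)\le e^{\eps/\chi}$. The martingale $h_k$ thus converges in $L^2(\nu)$
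to the density $h$, and $\|h-1\|_{L^2(\nu)}^2\le e^{\eps/\chi}-1$.
\end{proof}

\subsection{Proof of Proposition~\ref{split}}

Choose a strictly positive function $\mathfrak a\ge\max(|m|,\la D\ra)$ on $\VV$
with $\|\mathfrak a\|_q\le2\eps_*$. Enumerate $\VV$ so that $\mathfrak a(z_k)$ is
nonincreasing. Then $\mathfrak a(z_k)\le2\eps_*k^{-1/q}$. Take
$w(z_k)=k^{2\gamma}$. Since $D$ is symmetric and
$2w(x)w(y)\le w(x)^2+w(y)^2$,
\[
Y_0\le(1+\lambda)\sum_kk^{4\gamma}\mathfrak a(z_k)^2\le C\eps_*^2 .
\]
The sum converges because $2/q-4\gamma>1$.

Fix $\eps_1\le\eps_0$ so small that Lemma~\ref{reveal} with $\eps=\eps_1$ gives
$\|h-1\|_{L^2(\nu)}\le\frac1{16}$. Then fix $\eps_*$ so that
$Y_0\le\eps_1/16$. Let $A$ run over the atoms of the partition generated by the
values at $z_1,\dots,z_{\tau\wedge N}$. They all have positive
$\pi$-probability, and $\pi(A)=\pi^\tau(A)$. Call $A$ good if $\tau>N$ on $A$.
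The lemma gives
\[
\sum_A|\pi(A)-\nu(A)|\le\tfrac1{16},\qquad
\sum_{A\text{ not good}}\pi(A)\le\tfrac1{16}.
\]
Put $e_A=\min(\pi(A),\nu(A))$ for good $A$, and $e_A=0$ otherwise. With
$\alpha_A=\pi(A)-e_A$ and $\alpha'_A=\nu(A)-e_A$, we have
$\sum_A\alpha_A=\sum_A\alpha_A'\le\frac18$ and
\begin{equation}\label{three}
\pi-\nu=\sum_A\alpha_A\pi_A-\sum_A\alpha'_A\nu_A+\sum_Ae_A(\pi_A-\nu_A).
\end{equation}

On a good atom $Y_N\le\eps_1$, and all remaining weights are at least
$N^{2\gamma}$. Apply Lemma~\ref{reveal} again, now to $\pi_A$ on the remaining
sites and with weight $1$. The new initial value of $Y$ is at most
$\eps_1N^{-2\gamma}$. With the threshold $\eps=\eps_1N^{-\gamma}$ we obtain
\[
\pi_A-\nu_A=(h_A-1)\nu_A+\varrho_A,\qquad
\|h_A-1\|^2_{L^2(\nu_A)}\le CN^{-\gamma},\qquad
\|\varrho_A\|\le2N^{-\gamma Q},
\]
where both terms have total mass zero. The last sum in \eqref{three} therefore
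equals $h\nu+\varrho$, with
\[
h=\sum_{A\text{ good}}\frac{e_A}{\nu(A)}\,\mathbf 1_A\,(h_A-1),\qquad
\varrho=\sum_{A\text{ good}}e_A\varrho_A .
\]
Since $e_A\le\nu(A)$, the stated bounds follow.\qed

\section{Proofs of Section~\ref{S4}}\label{S8}

\subsection{The Equations for the Mean and the Covariance}

We work in the laboratory frame, and denote by $m_t,D_t$ the functions that
belong to $\pi_t$. For an edge $e$, let $T_e$ exchange its endpoints in every
argument of a function. Between inspections,
\begin{equation}\label{ode}
\dot m_t=\sum_e(T_e-1)m_t,\qquad
\dot D_t=\sum_e(T_e-1)D_t+\Gamma_t .
\end{equation}
The sums run over the edges that are switched on. The source is
$\Gamma_t(x,y)=(m_t(x)-m_t(y))^2$ if $\{x,y\}$ is such an edge, and zero
otherwise. Indeed, the off-diagonal function
$m_t\otimes m_t-D_t$ is the expectation of $(\eta(x)-\rho)(\eta(y)-\rho)$, and
it solves the second equation without source. Differentiating $m_t(x)m_t(y)$
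produces $\Gamma_t$. Note that $\|\Gamma_t\|_1\le C\|m_t\|_p^2$.

In case (W), \eqref{ode} contains the generators of $P_t$ and $P_t^{(2)}$. In
case (T) it differs from them by $2d$ terms of the form $T_e-1$, and a jump of
the tracer adds a term of the same form for the pair $\{X_t,X_t+z\}$. Applied to
$m_t$, such a term gives a \emph{dipole}, that is, a bounded multiple of
$\delta_x-\delta_y$ with $|x-y|\le C$. Applied to $D_t$, it gives a function of
bounded $\ell^1$-norm, by \eqref{row}.

Duhamel's formula and Lemma~\ref{read} now give
\begin{equation}
m_t=P_tm_0+\mathsf m_t,\qquad D_t=P_t^{(2)}D_0+\mathsf D_t,
\end{equation}
where
\begin{align}
\mathsf m_t&=\sum_{t_j\le t}P_{t-t_j}(\xi_j+\psi_j)
+\int_0^tP_{t-s}\psi(s)\,ds,\label{duh1}\\
\mathsf D_t&=\sum_{t_j\le t}P^{(2)}_{t-t_j}(\Xi_j+\Theta_j)
+\int_0^tP^{(2)}_{t-s}\Theta(s)\,ds.\label{duh2}
\end{align}
Each of $\psi_j$ and $\psi(s)$ is a sum of at most $2d$ dipoles, and
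\begin{equation}\label{sources}
\|\xi_j\|_1+\|\Xi_j\|_{1,2}+\|\Theta_j\|_1\le C,\qquad
\|\Theta(s)\|_1\le C\big(1+\|m_s\|_p^2\big).
\end{equation}
The inspection times are independent of everything else. Conditionally on all of
them, $(\xi_j)$ and $(\Xi_j)$ are martingale difference sequences, and the
operators in \eqref{duh1} and \eqref{duh2} are deterministic.

\subsection{The Contribution of Old Observations}

We use the following inequality of Pisier \cite{Ps}. Let $E=\ell^p$ or
$E=\ell^p(\ell^2)$, and let $d_j$ be $E$-valued martingale differences with
$\|d_j\|_E\le b_j$ for deterministic $b_j$. Then, for all $k\ge1$,
\begin{equation}\label{pisier}
\Big(\EE\Big\|\sum_jd_j\Big\|_E^k\Big)^{1/k}
\le C_k\Big(\sum_jb_j^p\Big)^{1/p}.
\end{equation}
Splitting $[0,t]$ into unit intervals and using Minkowski's inequality, we also
have, for each fixed $r>1$,
\begin{equation}\label{poisson}
\Big\|\sum_{t_j\le t}(1+u+t-t_j)^{-r}\Big\|_{L^k}\le C_k(1+u)^{1-r}.
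\end{equation}

Apply $P_u$ to \eqref{duh1}. By \eqref{A2}, \eqref{pisier} and \eqref{poisson}
with $r=\kappa p=\frac98$, the martingale part has $L^k(\ell^p)$-norm at most
$C_k(1+u)^{1/p-\kappa}$. By \eqref{A3} and \eqref{poisson} with
$r=\kappa+\frac12=\frac87$, the dipoles contribute at most $C_k(1+u)^{-1/7}$.
Since $\kappa-1/p=\frac1{14}$, we obtain
\begin{equation}\label{mshell}
\big\|\,\|P_u\mathsf m_t\|_p\big\|_{L^k}\le C_k(1+u)^{-1/14},
\end{equation}
uniformly in $t$ and in the initial state.

Now apply $P_u^{(2)}$ to \eqref{duh2}. The martingale part is estimated in the
same way, in $\ell^p(\ell^2)$. For the other terms we use \eqref{A4}, where
$2\kappa=\frac97$, together with \eqref{sources} and
\[
\|m_s\|_p^2\le2[m_0]^2(1+s)^{-2\beta}+2\|\mathsf m_s\|_p^2 .
\]
The last term has bounded moments, by \eqref{mshell}. This gives
\begin{equation}\label{Dshell}
\|P_u^{(2)}\mathsf D_t\|_{p,2}\le C[m_0]^2I(t,u)+Z(t,u),\qquad
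\|Z(t,u)\|_{L^k}\le C_k(1+u)^{-1/14},
\end{equation}
where
\[
I(t,u)=\int_0^t(1+u+t-s)^{-2\kappa}(1+s)^{-2\beta}\,ds .
\]
Dropping the second factor, or splitting the integral at $t/2$, shows that
\begin{equation}\label{Ibound}
I(t,u)\le C(1+u)^{-2/7},\qquad I(t,0)\le C(1+t)^{-2\beta}.
\end{equation}

\subsection{Proof of Proposition~\ref{weight}}

\emph{Part (a).} By \eqref{incr}, \eqref{A2} and \eqref{A4}, conditioning on one
site changes $[m]$ and $[D]$ by at most a constant. We do this at most $N$ times.

\medskip
\noindent\emph{Part (b).} The semigroups $P_u$ and $P_u^{(2)}$ are contractions
for $\|\cdot\|_p$ and $\|\cdot\|_{p,2}$, respectively. Hence
$[P_tm_0]\le[m_0]$ and $[P_t^{(2)}D_0]\le[D_0]$, and the supremum over $u$ can be
bounded by a sum over dyadic shells:
\[
[\mathsf m_t]\le2\sum_{j\ge0}2^{j\beta}\|P_{2^j-1}\mathsf m_t\|_p,\qquad
[\mathsf D_t]\le2\sum_{j\ge0}2^{j\beta}\|P^{(2)}_{2^j-1}\mathsf D_t\|_{p,2}.
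\]
Since $\beta<\frac1{14}$, the bounds \eqref{mshell}--\eqref{Ibound} can be summed
over $j$. We find
\[
[m_t]\le[m_0]+Z',\qquad [D_t]\le[D_0]+C[m_0]^2+Z'',
\]
where all moments of $Z',Z''\ge0$ are bounded uniformly in $t$ and $\pi$. Now (b)
follows from the subadditivity of $x\mapsto x^{1/3}$.

\medskip
\noindent\emph{Part (c).} Let $t'\ge\cW(\pi)^a$. Since $a\beta=3$, we have
$[m_0](1+t')^{-\beta}\le1$ and $[D_0](1+t')^{-\beta}\le1$. By
\eqref{mshell}--\eqref{Ibound} at $u=0$, there is a constant $C_2$ such that,
with probability at least $\frac12$,
\begin{equation}\label{bounded}
\|m_{t'}\|_p+\|D_{t'}\|_{p,2}\le C_2 .
\end{equation}
Independently of $\cF_{t'}$, there is no inspection in $(t',t'+g]$ with
probability $e^{-Mg}$. We show that for large $g$ these two events together force
$\pi_{t'+g}$ to be quiet.

Use the frame of the probe, which now stands still, and count time from $t'$. By
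\eqref{ode},
\[
m_g=R_gm_0,\qquad
D_g=R_g^{(2)}D_0+\int_0^gR^{(2)}_{g-s}\Gamma_s\,ds,\qquad
\|\Gamma_s\|_1=-\frac d{ds}\|m_s\|_2^2 .
\]
We apply \eqref{A1} and split the integral at $g/2$. With \eqref{bounded}, this
gives
\[
\|m_g\|_q+\|D_g\|_{q,2}\le
C_2\|R_g\|_{p\to q}+C_2^2\|R_{g/2}\|_{1\to q}+C_2^2\|R_{g/2}\|_{p\to2}^2 .
\]
By \eqref{A5}, the right side is at most $\eps_*$ for a sufficiently large
constant $g$. Thus (c) holds with $\delta_0=\frac12e^{-Mg}$.\qed

\appendix

\section{Relevant Heat Kernel Bounds}

\begin{lemma}
For $d\ge3$ and $u\ge0$,
\begin{gather}
\la P_u^{(2)}F\ra\le P_u\la F\ra,\qquad
\la R_u^{(2)}F\ra\le R_u\la F\ra,\label{A1}\\
\|P_uf\|_p\le C(1+u)^{-\kappa}\|f\|_1,\qquad
\|P_u^{(2)}F\|_{p,2}\le C(1+u)^{-\kappa}\|F\|_{1,2},\label{A2}\\
\|P_u(\delta_x-\delta_y)\|_p\le C|x-y|\,(1+u)^{-\kappa-1/2},\label{A3}\\
\|P_u^{(2)}F\|_{p,2}\le C(1+u)^{-2\kappa}\|F\|_1 .\label{A4}
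\end{gather}
Moreover, $R_u$ is a contraction on every $\ell^r$, and
\begin{equation}\label{A5}
\lim_{u\to\infty}\|R_u\|_{r\to r'}=0\qquad(1\le r<r').
\end{equation}
\end{lemma}

\begin{proof}
Since $\phi_u$ is a permutation,
$\|F(\phi_ux,\phi_u\,\cdot\,)\|_2=\la F\ra(\phi_ux)$. Minkowski's inequality gives
\eqref{A1}.

The kernel of $P_u$ is symmetric, stochastic and bounded by $C(1+u)^{-d/2}$. As
$\frac d2(1-\frac1p)\ge\kappa$, this gives the first bound in \eqref{A2}. The
second follows from \eqref{A1}.

The kernel of $P_u$ is a product of one-dimensional kernels, which are unimodal
and bounded by $C(1+u)^{-1/2}$. Hence
$\|P_u(\delta_x-\delta_y)\|_1\le C|x-y|(1+u)^{-1/2}$. Writing
$P_u=P_{u/2}P_{u/2}$ gives \eqref{A3}.

By (SR1), the random set $\phi_u\{x,y\}$ has a strongly Rayleigh law. By (SR2),
its occupation variables are negatively correlated. For $x'\ne y'$, therefore,
\[
\PP(\phi_ux=x',\ \phi_uy=y')\le
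\PP\big(x'\in\phi_u\{x,y\}\big)\,\PP\big(y'\in\phi_u\{x,y\}\big)
\le C(1+u)^{-d}.
\]
The kernel of $P_u^{(2)}$ is symmetric and stochastic, so
$\|P_u^{(2)}F\|_p\le C(1+u)^{-2\kappa}\|F\|_1$. Since
$\|\cdot\|_{p,2}\le\|\cdot\|_p$, we obtain \eqref{A4}.

Finally, the Nash inequality of $\ZZ^d$ also holds on $\ZZ^d\setminus\{0\}$. To
see this, extend a function to the origin by its value at one neighbouring site.
This changes the Dirichlet form and the $\ell^1$-norm by bounded factors. By
\cite{CKS}, the kernel of $R_u$ is then at most $Cu^{-d/2}$. It is symmetric and
stochastic, and interpolation gives \eqref{A5}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABF} L.~Avena, O.~Blondel, A.~Faggionato. Analysis of random walks in
dynamic random environments via $L^2$-perturbations. \emph{Stochastic Process.
Appl.} 128 (2018).

\bibitem{AHR} L.~Avena, F.~den Hollander, F.~Redig. Law of large numbers for a
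class of random walks in dynamic random environments. \emph{Electron. J.
Probab.} 16 (2011).

\bibitem{ASV} L.~Avena, R.~dos Santos, F.~V\"ollering. Transient random walk in
symmetric exclusion: limit theorems and an Einstein relation. \emph{ALEA} 10
(2013).

\bibitem{BBP} V.~Bach, M.~Ballesteros, A.~Pizzo. Existence and construction of
resonances for atoms coupled to the quantized radiation field. \emph{Adv. Math.}
314 (2017), 540--572.

\bibitem{BV16} S.~A.~Bethuelsen, F.~V\"ollering. Absolute continuity and weak
uniform mixing of random walk in dynamic random environment. \emph{Electron. J.
Probab.} 21 (2016).

\bibitem{BV24} S.~A.~Bethuelsen, F.~V\"ollering. Random walk on random walks in
high dimensions: non-perturbative results. Preprint (2024).

\bibitem{BHSST} O.~Blondel, M.~Hil\'ario, R.~dos Santos, V.~Sidoravicius,
A.~Teixeira. Random walk on random walks: higher dimensions. \emph{Electron. J.
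Probab.} 24 (2019).

\bibitem{BBL} J.~Borcea, P.~Br\"and\'en, T.~M.~Liggett. Negative dependence and
the geometry of polynomials. \emph{J. Amer. Math. Soc.} 22 (2009), 521--567.

\bibitem{Br} P.~Br\"and\'en. Polynomials with the half-plane property and matroid
theory. \emph{Adv. Math.} 216 (2007), 302--320.

\bibitem{CKS} E.~Carlen, S.~Kusuoka, D.~Stroock. Upper bounds for symmetric
Markov transition functions. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 23
(1987).

\bibitem{CE} Y.~Chen, R.~Eldan. Localization schemes: a framework for proving
mixing bounds for Markov chains. \emph{Proc. FOCS} (2022).

\bibitem{CKR} G.~Conchon-Kerjan, D.~Kious, P.-F.~Rodriguez. Sharp threshold for
the ballisticity of the random walk on the exclusion process. Preprint (2024).

\bibitem{HM} M.~Hairer, J.~C.~Mattingly. Yet another look at Harris' ergodic
theorem for Markov chains. In \emph{Seminar on Stochastic Analysis, Random Fields
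and Applications VI}, Birkh\"auser (2011).

\bibitem{HKT} M.~Hil\'ario, D.~Kious, A.~Teixeira. Random walk on the simple
symmetric exclusion process. \emph{Comm. Math. Phys.} 379 (2020), 61--101.

\bibitem{HS} F.~Huveneers, F.~Simenhaus. Random walk driven by the simple
exclusion process. \emph{Electron. J. Probab.} 20 (2015).

\bibitem{KV} C.~Kipnis, S.~R.~S.~Varadhan. Central limit theorem for additive
functionals of reversible Markov processes and applications to simple exclusions.
\emph{Comm. Math. Phys.} 104 (1986), 1--19.

\bibitem{LOV} C.~Landim, S.~Olla, S.~Volchan. Driven tracer particle in one
dimensional symmetric simple exclusion. \emph{Comm. Math. Phys.} 192 (1998),
287--307.

\bibitem{Li} T.~M.~Liggett. \emph{Interacting Particle Systems}. Springer (1985).

\bibitem{Lo} M.~Loulakis. Einstein relation for a tagged particle in simple
exclusion processes. \emph{Comm. Math. Phys.} 229 (2002), 347--367.

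\bibitem{MW} M.~Maxwell, M.~Woodroofe. Central limit theorems for additive
functionals of Markov chains. \emph{Ann. Probab.} 28 (2000), 713--724.

\bibitem{PU} M.~Peligrad, S.~Utev. A new maximal inequality and invariance
principle for stationary sequences. \emph{Ann. Probab.} 33 (2005), 798--815.

\bibitem{Ps} G.~Pisier. Martingales with values in uniformly convex spaces.
\emph{Israel J. Math.} 20 (1975), 326--350.

\bibitem{Pi} A.~Pizzo. One-particle (improper) states in Nelson's massless model.
\emph{Ann. Henri Poincar\'e} 4 (2003), 439--486.

\bibitem{RV} F.~Redig, F.~V\"ollering. Random walks in dynamic random
environments: a transference principle. \emph{Ann. Probab.} 41 (2013).

\bibitem{Sa} E.~Saada. A limit theorem for the position of a tagged particle in a
simple exclusion process. \emph{Ann. Probab.} 15 (1987), 375--381.

\bibitem{SVY} S.~Sethuraman, S.~R.~S.~Varadhan, H.-T.~Yau. Diffusive limit of a
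tagged particle in asymmetric simple exclusion processes. \emph{Comm. Pure Appl.
Math.} 53 (2000), 972--1006.

\bibitem{SZ} B.~Sturmfels, P.~Zwiernik. Binary cumulant varieties. \emph{Ann.
Comb.} 17 (2013), 229--250.

\bibitem{Va} S.~R.~S.~Varadhan. Self diffusion of a tagged particle in
equilibrium for asymmetric mean zero random walk with simple exclusion.
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 31 (1995), 273--285.

\end{thebibliography}

\end{document}
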